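\documentclass{article}

\usepackage{amsmath,amssymb}

\newcommand{\T}{\mathbf{T}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\ga}{\mathfrak{a}}
\newcommand{\gb}{\mathfrak{b}}
\newcommand{\gd}{\mathfrak{d}}
\newcommand{\gp}{\mathfrak{p}}
\newcommand{\rb}{\overline{\rho}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\SL}{SL}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{question}[thm]{Question}

\begin{document}

\title{The singularities of Hecke algebras of prime level}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

In this paper we determine the singularities of the weight~2 Hecke algebra at every prime level. The algebra is a complete intersection wherever it is Gorenstein, and at every other point it is cut out by a regular sequence from one fixed determinantal singularity.

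Write $\T_N$ for the ring generated by the operators $T_p$ ($p\nmid N$) and $U_q$ ($q\mid N$) on $S_2(\Gamma_0(N))$. A maximal ideal $\m$ of $\T_N$ has a semisimple Galois representation $\rho_\m$ with coefficients in $\T_N/\m$. We call $\m$ non-Eisenstein when $\rho_\m$ is absolutely irreducible, and we write $K_\m$ for the number field cut out by $\rho_\m$.

Let $q$ be prime. Mazur~\cite{mazur}, Gross~\cite{gross}, Edixhoven~\cite{edixhoven} and Buzzard~\cite{buzzard} showed that $(\T_q)_\m$ is Gorenstein unless $\m$ is non-Eisenstein, $\m$ lies above~2, and 2 splits completely in $K_\m$. We call such an $\m$ \emph{exceptional}. Kilford~\cite{kilford} found by computer that the Gorenstein property fails at an exceptional ideal for $q=431$, $503$ and $2089$. Wiese~\cite{wiese} proved that it fails whenever $\m$ is exceptional and $\rho_\m$ comes from a Katz form of weight one. Kilford and Wiese~\cite{kilford-wiese} computed many further examples, all of Cohen--Macaulay type~3. The analogous phenomenon in odd residue characteristic was explained by Calegari and Geraghty~\cite{cg}, using Snowden's description~\cite{snowden} of ordinary deformation rings.

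To describe the ring itself one needs an integral theorem of the form $R=\T$. The Taylor--Wiles method was extended to the prime~2 by Dickinson~\cite{dickinson}, Khare and Wintenberger~\cite{kw} and Kisin~\cite{kisin}, for representations with non-solvable image. The same hypothesis appears in the recent finiteness result \cite[Proposition~4.1.2]{egpz}. All three of Kilford's examples, however, are dihedral. Allen's lifting theorem~\cite{allen} for dihedral representations excludes those induced from an imaginary field in which 2 splits, and so excludes $431$ and $503$. The preprint~\cite{openai} announces the modularity of odd regular de Rham 2-adic representations with no residual hypothesis; this concerns points of characteristic zero, and we do not use it.

Our main theorem covers all primes and all maximal ideals.

\begin{thm}\label{main}
Let $q$ be a prime, $\m$ a maximal ideal of $\T_q$, and $\T$ the completion of $\T_q$ at $\m$. Put $k=\T_q/\m$ and $W=W(k)$.
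\begin{enumerate}
\item[(a)] If $\m$ is not exceptional, then $\T$ is a complete intersection.
\item[(b)] If $\m$ is exceptional, then for some $n\ge0$
$$\T\cong \mathcal{D}[[t_1,\dots,t_n]]/(f_1,\dots,f_{n+5}),$$
where $f_1,\dots,f_{n+5}$ is a regular sequence and $\mathcal D$ is the quotient of $W[[x_{ij}]]$ by the $2\times2$ minors of a generic $2\times4$ matrix $(x_{ij})$. In particular $\T$ has Cohen--Macaulay type~$3$ and is not Gorenstein.
\item[(c)] If $\m$ is exceptional, then the rank of $\T$ over $W$ is at least~$4$. It is at least~$8$ if $K_\m$ is totally real or $\rho_\m$ is not dihedral, and at least~$16$ if both hold. If the rank is~$4$, then $\T/2\T\cong k[x,y,z]/(x,y,z)^2$.
\end{enumerate}
\end{thm}

Thus $\T_q$ is Gorenstein if and only if it is locally a complete intersection. Kilford's rings at levels 431 and 503 have rank~4, so they are as small as possible. At level 2089 the field is totally real, so the rank is at least~8. The theorem does not say how often exceptional ideals occur.

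At composite level the odd primes contribute singularities as well, as B\"ockle, Khare and Manning~\cite{bkm} found in odd residue characteristic.

\begin{thm}\label{squarefree}
Let $N$ be odd and squarefree, and let $\m$ be a non-Eisenstein maximal ideal of $\T_N$ above~$2$. Then $(\T_N)_\m$ is a complete intersection if and only if no prime dividing $2N$ splits completely in $K_\m$.
\end{thm}

Both theorems come from identifying the Hecke algebra with a deformation ring, using the Taylor--Wiles method in Kisin's framed form. For a dihedral representation in characteristic~2, the usual auxiliary primes cannot detect all of the dual Selmer group. We therefore also allow primes at which Frobenius is a non-trivial unipotent element. The spaces of forms to be patched then have no evident bound on their rank. We deal with this by combining a lemma of Brochard~\cite{brochard} with an argument from Hochster's theory of solid modules~\cite{hochster}. The idea of adapting the auxiliary primes to a one-dimensional point of the deformation ring is taken from Skinner--Wiles~\cite{sw}, Pan~\cite{pan} and Newton--Thorne~\cite{nt}. For Theorem~\ref{squarefree} we also use Taylor's comparison of two deformation problems~\cite{taylor}.

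\section{The local rings $D_p$}\label{local}

Unless stated otherwise, $N$ is odd and squarefree, $\m\subset\T_N$ is non-Eisenstein and lies above~2, and $\T$ is the completion of $\T_N$ at $\m$. Put $k=\T_N/\m$, $W=W(k)$, $\rb=\rho_\m$ and $K=K_\m$. Note that $\det\rb=1$, so the only scalar in the image of $\rb$ is~1.

Let $S$ be the set of places dividing $2N\infty$, let $s=\#S$, and let $\varepsilon$ be the 2-adic cyclotomic character. For each prime $p$ fix an arithmetic Frobenius element $\phi_p$ in the decomposition group $G_p$, with $\varepsilon(\phi_2)=1$. For odd $p$ let $\tau_p$ be a generator of tame inertia.

Call a weight~2 eigenform \emph{admissible} if it has level $\Gamma_0(N)\cap\Gamma_1(N')$ with $N'$ prime to $2N$, and its eigenvalues for $T_p$ ($p\nmid NN'$) and $U_q$ ($q\mid N$) reduce to those given by $\m$. We use local-global compatibility for such forms~\cite{carayol1} without comment.

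\begin{prop}\label{loc}
For each $p\in S$ there is a complete local $W$-algebra $D_p$ carrying a lift $\rho$ of $\rb|_{G_p}$ and, if $p\mid N$ or if $p=2$ and $T_2\notin\m$, an eigenvalue $\alpha_p$ of $\rho(\phi_p)$. It represents a closed, conjugation-invariant condition on $(\rho,\alpha_p)$ which holds for all admissible forms. Put
$$D=\widehat{\bigotimes}_{p\in S}D_p,\qquad d=\det\rho(\phi_2),\qquad D'=D[y]/(y^2-d).$$
\begin{enumerate}
\item[(i)] $D$ and $D'$ are Cohen--Macaulay, flat over $W$ and of dimension $4s$, and $D'/2D'$ is reduced.
\item[(ii)] $D$ is a complete intersection if and only if no prime dividing $2N$ splits completely in $K$.
\item[(iii)] If $\rb$ is ramified at every prime dividing $N$, then $D'$ is a domain.
\end{enumerate}
\end{prop}

Each $D_p$ will be the completion of an explicit $W$-scheme $Z_p$ at the $k$-point given by $\m$. Let $V$ be the scheme of pairs of $2\times2$ matrices $X,Y$ such that all $2\times2$ minors of $(X\,|\,Y)$ vanish, and call the locus $X=Y=0$ the \emph{vertex}. The scheme $V$ is integral, Cohen--Macaulay and flat of relative dimension~5, and has type~3 at the vertex \cite[\S7.3]{bh}. Over any field, its subschemes $\tr Y=0$ and $\tr X=\tr Y=0$ are cones over rational normal scrolls of degree~4. They are therefore integral, of dimensions 4 and~3.

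Away from the vertex we can write locally
\begin{equation}\label{chart}
X=uw_1,\qquad Y=uw_2,
\end{equation}
where $u$ is a column with one entry equal to~1 and $w_1,w_2$ are rows. So $V$ is smooth there, and $\tr X=w_1u$ and $\tr Y=w_2u$ are part of a system of coordinates. It also follows that, on all of $V$,
\begin{equation}\label{mult}
EE'=\tr(E)E'\quad\text{for all linear combinations $E,E'$ of $X$ and $Y$.}
\end{equation}

\medskip\noindent\emph{The infinite place.}
Let $Z_\infty$ be the scheme of matrices of trace 0 and determinant $-1$, that is, the hypersurface $a^2+bc=1$. Its special fibre is a reduced quadric cone, and $Z_\infty$ is smooth over $W$ away from the apex of this cone. Our $k$-point is the apex exactly when $K$ is totally real.

\medskip\noindent\emph{The primes $q\mid N$.}
Every lift of $\rb|_{G_q}$ is tame. Let $\mathcal O=W[V][\alpha]/(\tr Y)$ and $h=\tr X-(q-1)\alpha$, and define $Z_q\subset\operatorname{Spec}\mathcal O$ by $hY=0$. Put
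$$\rho(\phi_q)=\alpha+X,\qquad\rho(\tau_q)=1+Y,\qquad\alpha_q=\alpha.$$
The relation $\phi_q\tau_q\phi_q^{-1}=\tau_q^q$ holds by (\ref{mult}). An admissible form gives a point of $Z_q$, with $\alpha$ its $U_q$-eigenvalue: we have $Y=0$ if the form is old at $q$, and $h=0$ if it is new.

Write $(Y)$ for the ideal generated by the entries of $Y$. As $h$ is not a zero divisor in $\mathcal O/(Y)=W[\alpha,X]/(\det X)$, there is an exact sequence
$$0\to W[Z_q]\to \mathcal O/(h)\oplus \mathcal O/(Y)\to \mathcal O/(h,Y)\to0.$$
The last three rings are flat and Cohen--Macaulay, of relative dimensions 4, 4 and~3, and the two in the middle have integral special fibres. Hence $Z_q$ is flat and Cohen--Macaulay of relative dimension~4, with reduced special fibre.

In the chart (\ref{chart}), the equation $\tr Y=0$ says that $w_2=c\,(-u_2,u_1)$ for a coordinate $c$. So $Z_q$ is there the hypersurface $hc=0$, and $D_q$ is formally smooth if $\rb$ is ramified at $q$. Our $k$-point lies on the vertex exactly when $q$ splits completely in $K$. In that case $D_q/2D_q$ has embedding dimension~8 and dimension~4, and its defining ideal contains the six independent minors. So it is not a complete intersection.

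\medskip\noindent\emph{The prime 2, when $T_2\in\m$.}
Here $\rb|_{G_2}$ is absolutely irreducible, with inertia acting through a group of order~3 \cite[Theorem~2.6]{edixhoven}. Let $D_2$ classify the finite flat lifts. The group schemes concerned are connected with connected dual, so Fontaine--Laffaille theory applies to them even at~2; see \cite[\S9]{fl} and \cite[\S3.2]{kw}. The filtered module of a lift has a basis $e_1,e_2$, unique up to a common scalar, such that $e_1$ spans $\mathrm{Fil}^1$, $\varphi_1(e_1)=e_2$ and $\varphi(e_2)=ae_2-de_1$.

Thus $D_2$ is a power series ring over $W$ in $a$, $d-1$ and three framing variables. An admissible form gives a point at which $a$ is its $T_2$-eigenvalue. Twisting by the unramified character with $\phi_2\mapsto\nu$ replaces $(a,d)$ by $(\nu a,\nu^2d)$.

\medskip\noindent\emph{The prime 2, when $T_2\notin\m$.}
Let $\overline\alpha$ be $T_2\bmod\m$, and let $\Lambda$ be the completion of $W[\alpha,\beta]$ at the point $(\overline\alpha,\overline\alpha^{-1})$. Let $\chi_1/\varepsilon$ and $\chi_2$ be the unramified characters sending $\phi_2$ to $\beta$ and $\alpha$. For a $\Lambda$-module $L$ of finite length, consider the continuous maps $b:G_2\to L$ with
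\begin{equation}\label{cocycle}
b(gg')=\chi_1(g)b(g')+b(g)\chi_2(g').
\end{equation}
Then $b/\chi_2$ is a cocycle with values in $L(\chi_1/\chi_2)$. By Kummer theory its restriction to inertia gives an element of $(\Q_2^{\rm nr})^\times\otimes L$. Let $Z_f(L)$ be the group of those $b$ for which this element has valuation zero. Kisin uses the same groups in \cite[\S2.4]{kisin}.

Write $H^i$ for $H^i(G_2,L(\chi_1/\chi_2))$. The valuation maps $H^1$ onto the kernel of $\beta-\alpha$ on $L$, as one sees by taking cup products with the Kummer class of~2. This kernel has the same order as $H^2$, by local duality. The Euler characteristic formula now shows that there are $\#H^0\cdot\#L$ classes of valuation zero. There are $\#L/\#H^0$ coboundaries, so $\#Z_f(L)=(\#L)^2$.

We choose $\sigma$ in the inertia group so that $b\mapsto(b(\phi_2),b(\sigma))$ is injective on $Z_f(k)$. If $\overline\alpha=1$, then $Z_f(k)$ is spanned by the characters of $\Q_2(\sqrt5)$ and $\Q_2(\sqrt{-1})$, and we take $\sigma$ with $\varepsilon(\sigma)=-1$. Otherwise $Z_f(k)$ is spanned by $\chi_1-\chi_2$, which is non-zero at $\phi_2$ and zero on inertia, and by some $b$ which is non-zero on inertia; we take $\sigma$ with $b(\sigma)\ne0$.

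By induction on the length, evaluation at $(\phi_2,\sigma)$ is injective on every $Z_f(L)$. By counting, it is a bijection onto $L^2$. In the limit we obtain solutions $\lambda,\mu:G_2\to\Lambda$ of (\ref{cocycle}), with values $(1,0)$ and $(0,1)$ at $(\phi_2,\sigma)$, such that
\begin{equation}\label{basis}
b=\lambda\, b(\phi_2)+\mu\, b(\sigma)\qquad\text{for all }b\in Z_f(L).
\end{equation}

Define $Z_2\subset V\times\operatorname{Spec}W[\alpha]$ by $\tr Y=\varepsilon(\sigma)-1$. Over its completion $D_2$ put $\alpha_2=\alpha$, $\beta=\alpha+\tr X$ and
\begin{equation}\label{rho}
\rho(g)=\chi_2(g)+E(g),\qquad E(g)=\lambda(g)X+\mu(g)Y.
\end{equation}
Applying (\ref{basis}) to $\chi_1-\chi_2$ gives $\tr E=\chi_1-\chi_2$. So by (\ref{mult}) and (\ref{cocycle}),
$$\rho(g)\rho(g')=\chi_2(gg')+\chi_1(g)E(g')+E(g)\chi_2(g')=\rho(gg').$$
Thus $\rho$ is a representation, of determinant $\chi_1\chi_2$. We have $X=\rho(\phi_2)-\alpha$ and $Y=\rho(\sigma)-1$, so $D_2$ represents a closed condition on $(\rho,\alpha)$.

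An admissible form comes from an ordinary 2-divisible group over $\Z_2$. Its representation is therefore $\left(\begin{smallmatrix}\chi_1&b\\0&\chi_2\end{smallmatrix}\right)$ in some basis, with $b$ of valuation zero and $\alpha$ the unit root of the Hecke polynomial. By (\ref{basis}) it has the form (\ref{rho}).

The scheme $Z_2$ is flat and Cohen--Macaulay of relative dimension~5, and smooth off the vertex. By (\ref{rho}), our $k$-point lies on the vertex exactly when 2 splits completely in $K$. In that case
\begin{equation}\label{vertex}
D_2=\mathcal D[[\alpha-1]]/(\tr Y+2),
\end{equation}
which has type~3 and so is not a complete intersection.

\medskip
This proves (ii), since a product of $k$-schemes is a complete intersection at a point if and only if each factor is. In the ordinary case, adjoining $y$ imposes the equation $\tr X=y^2/\alpha-\alpha$, which again defines a smooth scheme off the vertex. Its special fibre is Cohen--Macaulay and generically smooth, hence reduced. Near our point its generic fibre misses the vertex, because either $\tr Y=-2$ or $\tr X$ is a unit. In the case $T_2\in\m$, adjoining $y$ gives another power series ring.

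So $D'$ is a completed local ring of a product of flat Cohen--Macaulay $W$-schemes of finite type with reduced special fibres. These are excellent, and (i) follows. Under the hypothesis of (iii) their generic fibres are also smooth near our point. The product is then normal there by Serre's criterion, so $D'$ is a domain.

\section{The global rings $R_Q$}\label{global}

For a finite set $Q$ of primes outside $S$, let $R_Q$ classify the deformations of $\rb$ unramified outside $S\cup Q$, together with elements $\alpha_p$, which satisfy the conditions $D_p$. Put $R=R_\emptyset$. The ring $R_Q$ is topologically generated by the traces and the $\alpha_p$. Choosing a basis at each $p\in S$, up to a common scalar, gives a $D$-algebra
$$R_Q^\square\cong R_Q[[z_1,\dots,z_{4s-1}]].$$
We do not fix the determinant. The character $\eta=\varepsilon^{-1}\det\rho$ is unramified outside $Q$ and has pro-2 image, so we regard it as a Dirichlet character modulo $\prod_{v\in Q}v$. Over $R$ it is trivial.

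Let $\Gamma_S$ be the Galois group of the maximal extension of $\Q$ unramified outside $S$, and let $\Gamma\subset\Gamma_S$ be the kernel of $\varepsilon$.

\begin{prop}\label{primes}
Let $\gp$ be a prime of $R$ with $\dim R/\gp=1$, and let $\rho_\gp$ be the representation over $R/\gp$. There are $g_1,\dots,g_r\in\Gamma$ with $(\tr\rho_\gp(g_i))^2\neq4$ and the following property. If $Q=\{v_1,\dots,v_r\}$ and each $\phi_{v_i}$ is close enough to $g_i$ in $\Gamma_S$, then
\begin{enumerate}
\item[(i)] $R_Q^\square$ is a quotient of the $D$-algebra $P=D'[[t_1,\dots,t_{2r}]]$;
\item[(ii)] the kernel of $R_Q\to R$ is generated by $2r$ elements.
\end{enumerate}
Any given $g\in\Gamma$ with $\tr\rb(g)\neq0$ may be included among the $g_i$.
\end{prop}

We begin with $G=\Gal(K/\Q)$. By Dickson's classification, $G$ is either dihedral of order twice an odd number or $\SL_2(\F_{2^j})$ with $j\geq2$. In both cases its involutions are conjugate and generate it. By Tate~\cite{tate}, $\rb$ is ramified at some prime $q_0\mid N$, and inertia there has order~2. So $G$ is generated by inertia groups at $q_0$, and $K$ is linearly disjoint from $\Q(\mu_{2^\infty},\sqrt[4]2)$. In particular $\rb(\Gamma)=G$.

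Let $\ad$ be $M_2(k)$ with the adjoint action; the trace form identifies it with its Tate dual. We have $H^1(G,\ad)=0$. In the dihedral case this holds because $\ad$ is free over a Sylow 2-subgroup, and otherwise it is \cite[Lemma~42]{dickinson}. By inflation and restriction, the classes in $H^1(\Gamma_S,\ad)$ which vanish over $K(\mu_{2^\infty})$ form a space $H_0\cong\Hom(\Z_2^\times,k)$ of dimension~2.

Next we claim that $\rho_\gp(\Gamma)$ is Zariski dense in $\SL_2$. An irreducible proper closed subgroup of $\SL_2$ is finite or normalises a torus. In characteristic~0 both are impossible, as $\rho_\gp(\tau_{q_0})$ is a non-trivial unipotent element.

In characteristic~2 the whole of $\rho_\gp(\Gamma_S)$ lies in $\SL_2$. It suffices to show that this group is dense, because $\Gamma$ contains all commutators. Suppose that $\rho_\gp$ is induced from a character $\chi$ of a quadratic field. Inertia acts unipotently at each $q\mid N$, and also at 2 if $T_2\notin\m$. If $T_2\in\m$, then 2 is inert in the quadratic field. Over $(R/\gp)[\nu]/(\nu^2-1)$, the unramified twist of $\rho_\gp|_{G_2}$ by $\nu$ then has the same trace as $\rho_\gp|_{G_2}$, and so is the same deformation. Hence $\nu a=a$, so $a=0$; as $d=1$, the deformation $\rho_\gp|_{G_2}$ is constant. In every case $\chi^3$ is unramified everywhere, so $\rho_\gp$ has finite image. But if the image is finite, then the traces and the $\alpha_p$ generate a finite field, contrary to $\dim R/\gp=1$. This proves the claim. Since $\SL_2$ is connected, every non-empty open subset of $\Gamma$ contains an element $g$ with $(\tr\rho_\gp(g))^2\ne4$.

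We now choose the $g_i$. Let $F/K$ be the finite abelian extension cut out by all the classes in $H^1(\Gamma_S,\ad)$. Then $F(\mu_{2^\infty})/K$ is abelian, while $K(\sqrt{-1},\sqrt[4]2)/K$ is not, so $\sqrt[4]2\notin F(\mu_{2^\infty})$. Choose $g_1,g_2\in\Gamma$ which agree on $F$, with $\tr\rb(g_1)\ne0$, such that $g_1$ fixes $\sqrt[4]2$ and $g_2$ does not.

For $g\in\Gamma$ with $\rb(g)\neq1$, evaluation of cocycles at $g$ gives a map
$$\mathrm{ev}_g:H^1(\Gamma_S,\ad)\to\ad/(g-1)\ad,$$
which depends only on $g|_F$. The centraliser of $\rb(g)$ is spanned by 1 and $\rb(g)$, even when $\rb(g)$ is unipotent, and $(g-1)\ad$ is its orthogonal complement. These centralisers span $\ad$, by Burnside's theorem.

Let $\kappa\notin H_0$, and take $g'\in\Gamma$ with $\rb(g')=1$ and $\kappa(g')\neq0$. Then $\kappa(g')\notin(g-1)\ad$ for some $g$ as above. Since $\kappa(g'g)=\kappa(g')+\kappa(g)$, one of $\mathrm{ev}_g(\kappa)$ and $\mathrm{ev}_{g'g}(\kappa)$ is non-zero. We can therefore choose $g_3,\dots,g_r$, with $\rb(g_i)\ne1$ and $(\tr\rho_\gp(g_i))^2\ne4$, so that the kernels of the $\mathrm{ev}_{g_i}$ intersect in $H_0$. Adding further elements with $\tr\rb(g)\ne0$ preserves these properties.

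Suppose that $\phi_{v_i}$ and $g_i$ agree on $F(\mu_8,\sqrt[4]2)$. For $v\in Q$ the groups $H^0(G_v,\ad)$ and $H^1(G_v,\ad)$ have dimensions 2 and~4. Let $H_Q$ be the space of global classes which are unramified outside $S\cup Q$ and locally trivial on $S$. The dual Selmer group consists of the classes in $H^1(\Gamma_S,\ad)$ which are locally trivial on $Q$, so it is $H_0$. Wiles's formula \cite[\S2.3]{ddt} gives
$$\dim H_Q=2+2r-\sum_{p\in S}\dim H^0(G_p,\ad).$$
The tangent space of $R_Q^\square$ relative to $D$ maps onto $H_Q$, and the choices of bases give a kernel of dimension $\sum_{p\in S}\dim H^0(G_p,\ad)-1$. So this tangent space has dimension $2r+1$.

This is one variable too many. Khare and Wintenberger remove the corresponding excess by a twisting action; we use the square root $y$ instead. For $v\in Q$ choose $c_v\in\Z_v^\times$ with $c_v^2=2$. Then $\eta((c_v)_v)^2=\eta(2)=d$, so sending $y$ to $\eta((c_v)_v)$ makes $R_Q^\square$ a $D'$-algebra. To prove (i) it is enough to find a relative tangent vector along which $y$ is not constant.

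Let $[c_v]\in H^1(G_v,\ad)$ be the Kummer class of $c_v$ times the identity matrix. The derivative of $\eta$ along $\kappa\in H_Q$ is $\tr\kappa$, so the derivative of $y$ is the sum of local Tate pairings $\sum_{v\in Q}\langle\kappa,[c_v]\rangle$. Suppose that this vanishes on $H_Q$. By Poitou--Tate duality some global class $\kappa'$, unramified outside $S\cup Q$, restricts to $[c_v]$ at every $v\in Q$. These local classes are unramified, so $\kappa'\in H^1(\Gamma_S,\ad)$.

Now $c_{v_1}$ is a square, so $\mathrm{ev}_{g_1}(\kappa')=0$. But $c_{v_2}$ is not a square, so $\mathrm{ev}_{g_2}(\kappa')$ is the class of the identity matrix, which is non-zero because $\tr\rb(g_2)\ne0$. This contradicts $\mathrm{ev}_{g_1}=\mathrm{ev}_{g_2}$, and proves~(i).

Finally, the kernel in (ii) is the sum over $v\in Q$ of the ideals $I_v$ generated by the entries of $\rho(\tau_v)-1$. The tame relation shows that this matrix commutes with $\rb(\phi_v)$ modulo $\m_{R_Q}I_v$. Hence
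\begin{equation}\label{inertia}
\rho(\tau_v)-1\equiv\xi_v+\xi_v'\rho(\phi_v)\pmod{\m_{R_Q}I_v}
\end{equation}
for some $\xi_v,\xi_v'\in I_v$, and these two elements generate $I_v$ by Nakayama's lemma.

\section{$R=\T$}\label{patch}

For a weight~2 eigenform, the Hecke polynomial at a prime not dividing the level has distinct roots \cite[Theorem~2.1]{ce}. So the $U_q$ act semisimply, and $\T$ is reduced. By Carayol~\cite{carayol2} there is a lift of $\rb$ to $\T$. It satisfies the conditions $D_p$, since these can be checked on eigenforms. We obtain a map $R\to\T$, which is surjective: $T_p$ is a trace for odd $p\nmid N$, $U_q$ is the image of $\alpha_q$, and $T_2$ is the image of $\alpha_2+2d/\alpha_2$ or of $a$.

\begin{thm}\label{RT}
Suppose that $\rb$ is ramified at every prime dividing $N$. Then $R\to\T$ is an isomorphism, and $\T$ is the quotient of a power series ring over $D$ by a regular sequence.
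\end{thm}

We first need some commutative algebra. Let $M$ be a module over a commutative ring $C$. A sequence $u=(u_1,\dots,u_e)$ in $C$ is \emph{$M$-independent} if $\sum u_im_i=0$ implies that every $m_i$ lies in $(u)M$. Brochard \cite[Lemma~2.1]{brochard} proves the following, with no finiteness assumption. If $u$ is $M$-independent and $u=Ax$, with $x\in C^e$ and $A\in M_e(C)$, then $\det(A)m\in(u)M$ implies $m\in(x)M$.

\begin{lem}\label{ca}
Let $(P,\n)$ be a complete Cohen--Macaulay local ring of dimension~$e$, with canonical module $\omega$. Let $C$ be a commutative $P$-algebra and $M$ a $C$-module with $M\ne\n M$. Suppose that $u_1,\dots,u_e\in\sqrt{\n C}$, and that $(u_1^b,\dots,u_e^b)$ is $M$-independent for all $b\geq1$. Put
$$\ga=\{f\in P: fM\subset\n^jM\text{ for all }j\}.$$
Then $\ga$ is the annihilator of a non-zero submodule of $\omega$; in particular $\ga=0$ if $P$ is a domain. If $w\in P$ and an ideal $\gb\subset P$ satisfy $wM\subset(\gb+\n^j)M$ for all $j$, then $w\in\sqrt{\ga+\gb}$.
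\end{lem}

Let $x$ be any system of parameters of $P$, and let $j\ge0$. For large $b$ we can write $u_i^b=\sum_l A_{il}x_l^{j+1}$ with $A\in M_e(C)$. Suppose that $(x_1\cdots x_e)^jm$ lies in $(x_1^{j+1},\dots,x_e^{j+1})M$. By Cramer's rule,
$$\det(A)(x_1\cdots x_e)^jm\in(u_1^b,\dots,u_e^b)M.$$
Brochard's lemma, applied to the matrix $A\cdot\mathrm{diag}(x_l^j)$, gives $m\in(x)M$.

So $M/(x)M$ injects into the local cohomology module $H^e_\n(M)$, which is a direct limit of such quotients. Hence $H^e_\n(M)$ is non-zero and has annihilator $\ga$. The Matlis dual of $H^e_\n(M)=M\otimes_P H^e_\n(P)$ is $\Hom_P(M,\omega)$. Therefore the sum $I$ of the images of all maps $M\to\omega$ is non-zero and has annihilator $\ga$. Unlike $M$, the module $I$ is necessarily finitely generated. In the last assertion we thus have $wI\subset\bigcap_j(\gb+\n^j)I=\gb I$, and the determinant trick finishes the proof of the lemma.

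\medskip\noindent\emph{The modules.}
Fix a prime $\gp$ of $R$ with $\dim R/\gp=1$; such primes exist because $R$ surjects onto $\T$. Take $g_1,\dots,g_r$ and $P$ as in Proposition~\ref{primes}. Then $P$ is Cohen--Macaulay of dimension $e=4s+2r$; let $\n$ be its maximal ideal. By Chebotarev's theorem there are sets $Q_n$ as in that proposition, consisting of primes $v\equiv1\pmod{2^{n+2}}$, whose Frobenius elements tend to the $g_i$ as $n\to\infty$. Fix surjections $\pi_n:P\to R_{Q_n}^\square$.

Let $B$ be the quaternion algebra over $\Q$ ramified at $q_0$ and $\infty$. Let $U_0\subset\widehat B^\times$ be the group of adelic units of an Eichler order of level $(N/q_0)\prod_{v\in Q_n}v$. Map the two diagonal entries at each $v\in Q_n$ through a surjection $\F_v^\times\to\Z/2^n$. This gives a surjection
$$U_0\to\Delta_n=(\Z/2^n)^{2r},$$
with kernel $U_1$, say. The group $\Delta_n$ acts on the finite set $B^\times\backslash\widehat B^\times/U_1$, and the stabilisers are images of unit groups of orders in $B$. Such units have order dividing~12, and so have trivial image in $\Delta_n$. The action is therefore free.

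The $W$-valued functions on this set carry the operators $T_p$ and $S_p$ for $p\nmid N$, $p\notin Q_n$, and $U_q$ for $q\mid N$; here $U_{q_0}$ is the action of a uniformiser of $B_{q_0}$. Let $M_n$ be the localisation at the system of eigenvalues given by $\m$. It is free over $W[\Delta_n]$. By the Jacquet--Langlands correspondence it is non-zero and its eigenforms are admissible. So it is an $R_{Q_n}$-module, by the argument given for $\T$.

The automorphic representations occurring in $M_n$ are subquotients of tame principal series at each $v\in Q_n$. Hence, if $\tau_v$ is suitably normalised, each of the two generators $\delta$ of $\Delta_n$ belonging to $v$ satisfies the characteristic polynomial of $\rho(\tau_v)$ on $M_n$. That is,
\begin{equation}\label{diamond}
(\delta-1)^2=(\tr\rho(\tau_v)-2)\,\delta-(\det\rho(\tau_v)-1).
\end{equation}

Put $M_n^\square=M_n\otimes_{R_{Q_n}}R_{Q_n}^\square$, and let $C_n$ be the ring of its endomorphisms generated by $R_{Q_n}^\square$ and $\Delta_n$. We apply Lemma~\ref{ca} to
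$$C=\prod_nC_n,\qquad M=\prod_nM_n^\square\Big/\bigoplus_nM_n^\square,$$
taking for $u_1,\dots,u_e$ the number 2, the $2r$ elements $\delta-1$, and $z_1,\dots,z_{4s-1}$. Their squares lie in $\n C$ by (\ref{diamond}), and $M\neq\n M$ by Nakayama's lemma for each $M_n^\square$.

To check independence, let $\Omega=W[[u_2,\dots,u_e]]$ and $J=(u_1^b,\dots,u_e^b)\subset\Omega$. The module $M_n^\square$ is free over the quotient of $\Omega$ by the elements $\delta^{2^n}-1$, which lie in $J^2$ for large $n$. Since $J/J^2$ is free over $\Omega/J$ on the $u_i^b$, these are $M_n^\square$-independent for large $n$, and so $M$-independent.

By Proposition~\ref{loc}(iii) the ring $P$ is a domain, so
\begin{equation}\label{faithful}
\ga=0.
\end{equation}
This remains true if we pass to any subsequence of the $Q_n$. It is the only point at which we use the ramification hypothesis of Theorem~\ref{RT}.

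\medskip\noindent\emph{A presentation of $R$.}
For each $j$ we have $\ker\pi_n\subset\n^j$ for all large $n$. Otherwise, as $P$ is compact, elements of $\ker\pi_n$ outside $\n^j$ would converge along a subsequence to a non-zero element of $\ga$.

By Proposition~\ref{primes}(ii), the kernel of $R_{Q_n}^\square\to R$ is generated by the images of $e-1$ elements $f_{1,n},\dots,f_{e-1,n}$ of $P$. Pass to a subsequence along which $f_{i,n}\to f_i$ and the composite maps $P\to R$ converge to a map $\pi$. For fixed $j$ and large $n$, the map $\pi$ then identifies $R/\m_R^j$ with
$$P/(f_{1,n},\dots,f_{e-1,n},\n^j)=P/(f_1,\dots,f_{e-1},\n^j).$$
Hence it induces an isomorphism
\begin{equation}\label{presentation}
P/(f_1,\dots,f_{e-1})\cong R.
\end{equation}

\medskip\noindent\emph{Removing the auxiliary primes.}
Let $\gamma\in\ker(R\to\T)$; we show that $\gamma\in\gp$. Lift $\gamma$ to $\gamma_n\in R_{Q_n}$, and choose $w_n\in P$ with
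$$\pi_n(w_n)=\gamma_n\prod_{v\in Q_n}\theta_v,\qquad\theta_v=v(\tr\rho(\phi_v))^2-(1+v)^2\det\rho(\phi_v).$$
Let $\gd$ be the augmentation ideal of $W[\Delta_n]$. The module $M_n/\gd M_n$ is torsion-free, and its eigenforms have Iwahori-fixed vectors at every $v\in Q_n$. If such a form is special at some $v$, then $\theta_v$ kills it. If not, it comes from $S_2(\Gamma_0(N))$, and $\gamma_n$ kills it. So $w_nM_n^\square\subset\gd M_n^\square$. Since $\gd$ has $2r$ generators, (\ref{diamond}) gives
$$w_n^{2r+1}M_n^\square\subset\gd^{2r+1}M_n^\square\subset(f_{1,n},\dots,f_{e-1,n})M_n^\square.$$

Pass to a further subsequence with $w_n\to w$. Then $w^{2r+1}M$ is contained in $(f_1,\dots,f_{e-1},\n^j)M$ for all $j$. By Lemma~\ref{ca} and (\ref{faithful}), the element
$$\pi(w)=\gamma\prod_{i=1}^r\bigl((\tr\rho(g_i))^2-4\bigr)$$
of $R$ is nilpotent. None of the factors in the product lies in $\gp$, so $\gamma\in\gp$.

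This holds for every $\gp$ with $\dim R/\gp=1$. In a Noetherian local ring, each non-maximal prime is an intersection of such primes. So $\ker(R\to\T)$ is nilpotent, and $R$ is finite over $W$. It follows from (\ref{presentation}) that $f_1,\dots,f_{e-1},2$ is a system of parameters of $P$, and hence a regular sequence. In particular $R$ is flat over $W$.

\medskip\noindent\emph{The ring $R$ is reduced.}
It is now enough to show that $R[1/2]$ has no non-zero tangent vector. Each of its points comes from an eigenform $f$ which is special at $q_0$, and so does not have complex multiplication. A tangent vector gives a first-order deformation of $\rho_f$ which is de Rham at~2. Indeed, if $T_2\in\m$ it is crystalline. If $T_2\notin\m$, the point is off the vertex, so by (\ref{chart}) and (\ref{rho}) the deformation is an extension of $\chi_2$ by $\chi_1$, and such ordinary representations are semistable.

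The class of the deformation thus lies in $H^1_g(\Q,\ad\rho_f)$, which equals $H^1_f(\Q,\ad\rho_f)$ because the local components of $f$ are generic \cite[\S1]{nt}. Newton and Thorne \cite[Theorem~B]{nt} prove that this group vanishes for every non-CM newform of weight at least~2, for any coefficient prime. So the traces are constant along the tangent vector.

The $\alpha_p$ are then constant too, as each is a simple root of the characteristic polynomial of $\rho_f(\phi_p)$. For $p\mid N$ this follows from \cite{ce} if $f$ is old at $p$, and the roots are $\alpha_p$ and $p\alpha_p$ if $f$ is new. For $p=2$ the roots are $\alpha_2^{\pm1}$, and $\alpha_2$ has complex absolute value $\sqrt2$.

Hence $R$ is reduced and $R=\T$. By (\ref{presentation}), $\T$ is the quotient of $D[[y-1,t_1,\dots,t_{2r}]]$ by the regular sequence $y^2-d,f_1,\dots,f_{e-1}$. This proves Theorem~\ref{RT}.

\section{$\T_q$}

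We can now prove Theorem~\ref{main}. Two cases of (a) are classical. If $\m$ is Eisenstein, then the Eisenstein ideal is principal in $\T$ by Mazur \cite[II.14 and II.18]{mazur}, so $\T$ is generated by one element over $W$ and is a complete intersection. If $\m$ is non-Eisenstein of odd residue characteristic, then $\T$ is a complete intersection by the theorem of Wiles and Taylor--Wiles \cite[Theorem~3.42 and Proposition~4.7]{ddt}.

Let $\m$ be non-Eisenstein and above~2. Then $q=q_0$, so Theorem~\ref{RT} applies. If $\m$ is not exceptional, then $D$ is a complete intersection by Proposition~\ref{loc}(ii), and so is $\T$. This proves~(a).

If $\m$ is exceptional, then $D_2$ is given by (\ref{vertex}), $D_q$ is a power series ring over $W$, and $D_\infty$ is a hypersurface. So $\T$ is the quotient of a power series ring over $\mathcal D$ by a regular sequence, whose length is determined by $\dim\mathcal D=6$. Adjoining variables and dividing by a regular sequence preserve the Cohen--Macaulay type. This proves~(b).

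The rank of $\T$ is the length of $\T/2\T$, which is the quotient of a power series ring over $D/2D$ by a system of parameters. This length is at least the Hilbert--Samuel multiplicity of $D/2D$. The scroll contributes a factor~4 to the multiplicity, and the quadric cone contributes a further factor~2 when $K$ is totally real. The embedding dimension of $\T/2\T$ is at least~3, the codimension of the scroll. So if the length is~4, then $\T/2\T\cong k[x,y,z]/(x,y,z)^2$.

It remains to gain a factor~2 when $\rb$ is not dihedral. Then $G$ is perfect, so $\sqrt q\notin K(\mu_{2^\infty})$. We include among the $g_i$ an element which moves $\sqrt q$ and has $\tr\rb(g_i)\ne0$. For the corresponding prime $v\in Q_n$, (\ref{inertia}) shows that $\det\rho(\tau_v)-1$ can replace $\xi_v'$ as a generator of $I_v$. Moreover
$$\alpha_q^2=\eta(q)=\prod_{v'\in Q_n}\det\rho(\tau_{v'})^{m_{v'}}$$
with $m_v$ odd, because $q$ is not a square modulo $v$. So we may take $f_{1,n}=\alpha_q^2-1$ for every $n$. Modulo~2 the parameter $f_1$ is then $(\alpha_q-1)^2$. In a Cohen--Macaulay ring, squaring one parameter doubles the length of the quotient, and (c) follows.

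\section{Other levels}

We finish by proving Theorem~\ref{squarefree}. By Proposition~\ref{loc}(ii), it suffices to obtain the conclusion of Theorem~\ref{RT}. For this we need only prove (\ref{faithful}) when $P$ is not assumed to be a domain.

We first enlarge $N$. Choose a prime $p_0\equiv3\pmod4$, not dividing $N$, with $\tr\rb(\phi_{p_0})\neq0$. No form on $\Gamma_0(Np_0)$ which is new at $p_0$ gives rise to $\rb$. So the completion of $\T_{Np_0}$ at a maximal ideal corresponding to $\m$ is a local factor of the finite \'etale $\T$-algebra $\T[U]/(U^2-T_{p_0}U+p_0)$. It is a complete intersection exactly when $\T$ is, and $p_0$ does not split completely in $K$. We may therefore assume that $p_0\mid N$. The ring $D_{p_0}$ is formally smooth, since $h$ is a unit in it.

Let $\Sigma$ be the set of primes dividing $N$ at which $\rb$ is unramified, with $p_0$ removed if necessary so that $\prod_{q\in\Sigma}\bigl(\frac{-1}q\bigr)=1$. Following Taylor~\cite{taylor}, we compare our deformation problem with a second one which agrees with it modulo~2. For $q\in\Sigma$, replace the equations $\tr Y=0$ and $hY=0$ of $Z_q$ by
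$$\tr Y=-2,\qquad(\tr X)Y+2X=0,$$
and call the resulting scheme $Z_q^-$. By (\ref{mult}), the matrix $1+Y$ has square~1 and commutes with $\alpha+X$, so these again define a representation of $G_q$. The special fibres of $Z_q^-$ and $Z_q$ coincide. The generic fibre of $Z_q^-$ is smooth, being parametrised by $\alpha$, $\tr X$ and the rank one idempotent $-Y/2$.

We claim that $Z_q^-$ is flat. In the chart (\ref{chart}) its second equation reads $(w_1u)w_2=(w_2u)w_1$, which is equivalent to the single equation $\det(w_1,w_2)=0$. This equation is non-zero modulo~2 on the smooth scheme $w_2u=-2$, so $Z_q^-$ is flat off the vertex. The vertex is nowhere dense in the special fibre, which is reduced. Hence the ideal of 2-power torsion vanishes modulo~2, so it equals twice itself and is zero.

Define $R_Q^-$ and $P^-$ using the $Z_q^-$. The character $\varepsilon^{-1}\det\rho$ is now the product of the Legendre symbols at $\Sigma$ and a character $\eta$ modulo $\prod_{v\in Q}v$. We define $y$ from $\eta$ as before, so that its equation in $P^-$ is $y^2=\pm d$, with sign $\prod_{q\in\Sigma}\bigl(\frac2q\bigr)$. Then $P^-/2=P/2$ and $R_Q^-/2=R_Q/2$, and each $\pi_n\bmod2$ lifts to a surjection from $P^-$ to the framed version of $R_{Q_n}^-$. Every local factor of $P^-$ has smooth generic fibre, so the proof of Proposition~\ref{loc}(iii) shows that $P^-$ is a Cohen--Macaulay domain.

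Define $M_n^-$ like $M_n$, using functions on which $U_1$ acts through the product, over $q\in\Sigma$, of the Legendre symbol of the lower right entry. The unit groups of the orders involved contain no element of order~4, because $x^2+1$ is irreducible modulo $p_0$. Our character is trivial on $-1$, and hence on these groups. It follows that $M_n^-$ is free over $W[\Delta_n]$, and that $M_n^-/2=M_n/2$ as Hecke modules.

For an eigenform in $M_n^-$ and $q\in\Sigma$, the representation of $G_q$ is the sum of a character which is quadratic on inertia and the unramified character given by $U_q$. This is a point of $Z_q^-$, so $R_{Q_n}^-$ acts on $M_n^-$. The two actions on $M_n/2$ agree, since the traces of Frobenius elements and the $\alpha_p$ act by the same Hecke operators. Form $M^-$ as in Section~\ref{patch}. Lemma~\ref{ca} applies to it, and its ideal $\ga^-$ is zero because $P^-$ is a domain.

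Now let $f\in\ga$, and choose $f^-\in P^-$ with the same reduction modulo~2. Since $M^-/2=M/2$, we have $f^-M^-\subset(2,\m_{P^-}^j)M^-$ for all $j$. By Lemma~\ref{ca}, $f^-$ is nilpotent modulo~2. As $P/2$ is reduced, this gives $\ga\subset2P$. But $\ga$ is the annihilator of a submodule of $\omega$, and $\omega$ has no 2-torsion. So $\ga=2\ga$, and $\ga=0$ by Nakayama's lemma. This proves (\ref{faithful}), and with it Theorem~\ref{squarefree}.

\medskip
Theorem~\ref{main} describes the Hecke algebra at every exceptional ideal, but it does not count these ideals. Kilford~\cite{kilford} asked whether they occur at infinitely many prime levels. The Cohen--Lenstra heuristics, applied to the dihedral ones, suggest a stronger question.

\begin{question}
Does $\T_q$ have an exceptional maximal ideal for a positive proportion of all primes~$q$?
\end{question}

\end{document}
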